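\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tg}{\tilde g}
\newcommand{\nb}{\underline n}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\scri}{\mathcal I^+}
\newcommand{\am}{\mathfrak a}
\newcommand{\Omo}{\mathring\Omega}
\newcommand{\Uo}{\mathring U}
\newcommand{\Ho}{\mathring H}

\begin{document}
\title{Future complete vacuum spacetimes containing colliding impulsive gravitational waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
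We prove that small Cauchy data for the Einstein vacuum equations which contain finitely many expanding impulsive gravitational waves have a future causally geodesically complete development. We assume that the data are Schwarzschild outside a compact set and that no three wave fronts meet. No symmetry is assumed. Every two waves collide, along a surface that extends to future null infinity. The curvature has a delta singularity on the fronts for all time, and the metric is smooth everywhere else. We also construct such data, with any number of waves and with freely prescribed amplitude profiles.
\end{abstract}

\section{Introduction}

We study the global Cauchy problem for the Einstein vacuum equations
\begin{equation}\label{eve}
\Ric(\tg)=0
\end{equation}
in $1+3$ dimensions, for data that contain \emph{impulsive gravitational waves}. The metric of such a wave is only Lipschitz, and its curvature has a delta singularity on a null hypersurface, which we call the \emph{front}.

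The classical example of a collision of two such waves, due to Khan and Penrose, ends in a spacelike singularity. Our aim is to show that weak expanding waves behave in the opposite way: they pass through each other, escape to null infinity, and leave a complete spacetime behind. We begin with informal versions of the two results. The precise statements are Theorems \ref{thm:main} and \ref{thm:data}.

\begin{theorem}
Consider small vacuum data on $\R^3$ which are Schwarzschild outside a compact set and contain outgoing impulsive waves on the boundaries of $N$ disjoint strictly convex bodies. If $N\ge3$, assume that no three of the corresponding Minkowskian fronts meet, even at infinity. Then the data have a future development such that:

i) every future directed causal geodesic is complete;

ii) every two fronts collide, the delta singularities persist on the fronts up to null infinity, and no other singularity of any order appears;

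iii) there is a piecewise smooth conformal compactification with a regular point at future timelike infinity.
\end{theorem}

\begin{theorem}
Such data exist for every $N$, and the profile of each wave on its initial sphere can be prescribed freely.
\end{theorem}

\subsection{Historical remarks}

Impulsive waves were introduced by Penrose \cite{Pe}. Their collisions were first studied in plane symmetry, by Khan--Penrose \cite{KP} and Szekeres \cite{Sz}; see \cite{Yu} for almost plane waves. The theory without symmetry is due to Luk and Rodnianski, who solved the local characteristic problem for one wave \cite{LR1} and for two colliding waves \cite{LR2}. Luk and Van de Moortel \cite{LV1,LV2} treated the local interaction of three waves in polarized $U(1)$ symmetry. In the large data regime, J.~Li \cite{Li} has shown that two colliding beams can form an outer trapped surface.

The work closest to ours is that of Angelopoulos \cite{An}. He propagates an impulsive wave from characteristic data to null infinity, in a thin strip of retarded time. Those spacetimes are semi-global: they contain a piece of null infinity but are not future complete.

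For regular data, the stability of Minkowski space goes back to Friedrich \cite{Fr} in the hyperboloidal setting and to Christodoulou--Klainerman \cite{CK} in the asymptotically flat one. See \cite{LiR,Gr,LOW} and the survey \cite{Sh} for later results. All of these require curvature at least in $L^2_{loc}$, which excludes impulsive waves.

We use several known ideas. Corvino \cite{Co} and Chru\'sciel--Delay \cite{CD} combined Friedrich's method with data that are Schwarzschild near infinity. The wave formulation of Friedrich's equations is due to Paetz \cite{Pa}, and the reduction of a characteristic problem to a Cauchy problem is due to Rendall \cite{Re}. The junction conditions and the transport law for the amplitude at finite distance are classical \cite{BI,CB}. Our data are built with the obstruction-free gluing of Czimek--Rodnianski \cite{CR}, in the form proved by Mao--Oh--Tao \cite{MOT}. Gluing into Brill--Lindquist data was used before in \cite{ACP,SW}.

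\subsection{Motivation}

i) The construction of a future geodesically complete spacetime from Cauchy data containing colliding impulsive waves is put forward in \cite[\S1.2]{An} as the goal of which the semi-global problem is one part. To our knowledge no such construction has appeared, even for a single wave. We obtain one for any number of waves, as a consequence of a stability theorem.

ii) It is also asked in \cite{An} which feature of the Khan--Penrose solution is responsible for its singularity. In our spacetimes the waves collide for all time, on surfaces of infinite area, and no singularity results. The stability of the Khan--Penrose solution itself is not addressed here.

iii) In a global problem one has to know what a collision does at infinity. We show that the jump relations across a front are regular in the conformal picture, even where two fronts cross on null infinity.

\subsection{Outline of the paper}

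Section \ref{s:coord} describes the fronts and the coordinates, Section \ref{s:eq} the equations, and Section \ref{s:norm} the data. The main theorems are stated in Section \ref{s:thm}. Section \ref{s:basic} contains the basic propositions on characteristic problems and on jumps. In Section \ref{s:gauge} we put the data in our gauge. Sections \ref{s:p1} and \ref{s:p2} contain the proofs of the two theorems.

\section{Wave fronts and coordinate system}\label{s:coord}

Let $\eta$ be the Minkowski metric, with coordinates $(t,x)$ and $r=|x|$. Fix $R\ge1$ and pairwise disjoint compact convex bodies $K_1,\dots,K_N\subset\{r<R\}$, whose boundaries are smooth with positive Gauss curvature. Let $h_i(\omega)=\max_{x\in K_i}x\cdot\omega$ for $\omega\in\mathbb S^2$. The Minkowskian fronts are
\[
\Ho_i=\{t=\dist(x,K_i),\ x\notin \operatorname{int}K_i\}.
\]
We assume that they have no triple points:
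\begin{equation}\label{triple}
\text{for no $x$ do three of the $\dist(x,K_i)$ coincide, and for no $\omega$ do three of the $h_i(\omega)$ coincide.}
\end{equation}

Put $T=R+4$ and $y=(t+T,x)$. On $\{t+T>r\}$ introduce
\[
X=\frac{y}{\eta(y,y)},\qquad \Omo=-\eta(X,X)=\frac1{(t+T)^2-r^2}.
\]
The metric $\Omo^2\eta$ is the standard Minkowski metric in the coordinates $X=(X^0,\vec X)$, and the region becomes the interior of the past cone of $X=0$. The cone is future null infinity $\scri$, and its vertex is timelike infinity.

Choose a smooth $f\ge0$ with $|f'|<1$, with $f=0$ for $r\le R+2$, and with $f=1-T+\sqrt{1+r^2}$ for large $r$. Let $\Sigma'=\{t=f(r)\}$. Near $\scri$ this is the plane $X^0=-\frac12$, and we continue it beyond $\scri$ by that plane.

Let $p\in\partial K_i$ have outer normal $\omega$. The generator of $\Ho_i$ through $p$, parametrized by $\varsigma=1/t$, is
\[
X=-\frac{(1+\varsigma T,\ \omega+\varsigma p)}{2(T-h_i(\omega))+\varsigma(T^2-|p|^2)} .
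\]
Hence $\Ho_i$ extends as a smooth null hypersurface across $\scri$, transversally to it and away from the vertex. Two fronts are transversal wherever they meet. Otherwise they would share a generator, and the bodies would share a point. By \eqref{triple}, no three fronts meet in the closed cone.

Fix a small ball $O$ about $X=0$ that meets no front. Let $\K$ be the compact region between $\Sigma'$ (the \emph{bottom}) and a spacelike hypersurface lying slightly above the closed past cone (the \emph{top}). We take the top so low that the properties just listed hold in $\K$, and that $X^0<0$ on $\K\setminus O$. During the proof we lower the top slightly a finite number of times, without further mention. It always stays above the closed cone.

\section{The equations}\label{s:eq}

We write $g=\Omega^2\tg$ and impose the gauge conditions
\begin{equation}\label{gauge}
\Box_{\tg}\Omega=0,\qquad \Box_gX^\alpha=0 .
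\end{equation}
The first says that $g$ has zero scalar curvature. Unless stated otherwise, indices and covariant derivatives refer to $g$. Let $\Lambda_\beta=g_{\beta\lambda}g^{\mu\nu}\Gamma^\lambda_{\mu\nu}$. Then $\Ric_{\alpha\beta}-\nabla_{(\alpha}\Lambda_{\beta)}$ equals $-\frac12g^{\mu\nu}\partial_\mu\partial_\nu g_{\alpha\beta}$ plus terms of first order. We use two systems of wave equations.

\medskip\noindent\textbf{The singular system.}
The unknown is $V=(g,\Omega,\pi)$, where $\Omega>0$ and $\pi$ is a 1-form. Put
\begin{equation}\label{sL}
s=\frac{g^{-1}(\pi,\pi)}{2\Omega},\qquad L_{\alpha\beta}=\Omega^{-1}\big(sg_{\alpha\beta}-\nabla_{(\alpha}\pi_{\beta)}\big).
\end{equation}
The equations are
\begin{equation}\label{sing}
\Ric_{\alpha\beta}-\nabla_{(\alpha}\Lambda_{\beta)}=2L_{\alpha\beta},\qquad
g^{\mu\nu}\partial_\mu\partial_\nu\Omega=4s,\qquad
g^{\mu\nu}\partial_\mu\partial_\nu\pi_\alpha+\partial_\alpha g^{\mu\nu}\partial_\mu\pi_\nu=4\partial_\alpha s .
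\end{equation}
Let $z=\pi-d\Omega$. The last two equations give
\begin{equation}\label{subz}
g^{\mu\nu}\partial_\mu\partial_\nu z_\alpha+\partial_\alpha g^{\mu\nu}\partial_\mu z_\nu=0 .
\end{equation}
When $z=0$, the conformal transformation law of the Ricci tensor gives
\begin{equation}\label{subL}
\Ric(\Omega^{-2}g)_{\alpha\beta}=\nabla_{(\alpha}\Lambda_{\beta)}-\Omega^{-1}(\Lambda^\lambda\partial_\lambda\Omega)\,g_{\alpha\beta}.
\end{equation}
The contracted Bianchi identity then gives a linear homogeneous wave system for $\Lambda$.

We call a solution of \eqref{sing} \emph{physical} if $z=\Lambda=0$. Equivalently, $\pi=d\Omega$ and $\tg=\Omega^{-2}g$ solves \eqref{eve} and \eqref{gauge}.

\medskip\noindent\textbf{The regular system.}
The \emph{prolongation} of $V$ is $U=(g,\Omega,s,L,d)$, where $d^\alpha{}_{\beta\mu\nu}$ is the Weyl tensor of $g$ divided by $\Omega$. Write $(v\wedge w)Z=g(w,Z)v-g(v,Z)w$, and let $d(Y,Y')$ be the endomorphism $d^\alpha{}_{\beta\mu\nu}Y^\mu Y'^\nu$. The prolongation of a physical solution satisfies Friedrich's equations \cite{Fr}, \cite[\S2.1]{Pa}:
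\begin{gather}
\nabla_\mu\nabla_\nu\Omega=sg_{\mu\nu}-\Omega L_{\mu\nu},\qquad \nabla_\mu s=-L_{\mu\nu}\nabla^\nu\Omega,\qquad g(\nabla\Omega,\nabla\Omega)=2\Omega s,\label{fr1}\\
\nabla_\mu L_{\nu\beta}-\nabla_\nu L_{\mu\beta}=d_{\alpha\beta\mu\nu}\nabla^\alpha\Omega,\qquad \nabla^\alpha L_{\alpha\beta}=0,\qquad \nabla^\alpha d_{\alpha\beta\mu\nu}=0,\label{fr2}\\
R(Y,Y')=\Omega\, d(Y,Y')+LY\wedge Y'+Y\wedge LY'.\label{fr3}
\end{gather}
Taking one more derivative yields \cite[\S3.1]{Pa}
\[
\Ric=2L,\quad \Box\Omega=4s,\quad \Box s=\Omega|L|^2,\quad \Box L=L*L+\Omega\, d*L,\quad \Box d=\Omega\, d*d,
\]
where $*$ stands for contractions. Second derivatives of $g$ enter the tensorial wave operator only through $g^{\mu\nu}\partial_\mu\Gamma^\lambda_{\nu\beta}$. When $\Lambda=0$, this is expressed by $\Ric=2L$ and terms of first order. So $U$ solves a system
\begin{equation}\label{reg}
g^{\mu\nu}\partial_\mu\partial_\nu U=\mathcal F(U,\partial U),
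\end{equation}
with $\mathcal F$ polynomial in $U$, $\partial U$ and $g^{-1}$. No negative power of $\Omega$ occurs. Minkowski space gives the solution $\Uo=(\eta,\Omo,-2,0,0)$ on all of $\R^4$.

We call $U$ \emph{physical} if it is the prolongation of a physical $V$. Where $\Omega>0$, this is the vanishing of a finite list $\Z(U)$ of differential expressions: the residuals of \eqref{sing} at $V=(g,\Omega,d\Omega)$, the form $\Lambda$, and the difference between $U$ and the prolongation of that $V$.

\section{Definition of the data and norms}\label{s:norm}

For a Lipschitz metric, the curvature $\partial\Gamma+\Gamma\Gamma$ is a well defined distribution. Let $\tg$ be continuous, and smooth up to the boundary on both sides of a null hypersurface $H=\{u=0\}$. Take $u$ increasing to the future. Superscripts $+$ and $-$ refer to the future and past sides, and $[\,\cdot\,]$ is the difference $+$ minus $-$. We write $n$ both for $du$ and for the dual vector, which is tangent to the generators. We also write $n\odot w=n\otimes w+w\otimes n$. On $H$ we have $[\partial_\mu\tg]=n_\mu\gamma$ for a symmetric tensor $\gamma$, and
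\begin{equation}\label{C}
C^\lambda_{\alpha\beta}:=[\Gamma^\lambda_{\alpha\beta}]=\tfrac12\big(n_\alpha\gamma^\lambda_\beta+n_\beta\gamma^\lambda_\alpha-n^\lambda\gamma_{\alpha\beta}\big).
\end{equation}
The singular parts of the Riemann and Ricci tensors are therefore
\begin{equation}\label{delta}
\delta(u)\big(n_\mu C^\alpha_{\nu\beta}-n_\nu C^\alpha_{\mu\beta}\big)
\qquad\text{and}\qquad
\tfrac12\delta(u)\,n\odot\xi,\qquad \xi:=\gamma(n,\cdot)-\tfrac12(\tr\gamma)\,n .
\end{equation}
So $\tg$ solves \eqref{eve} if and only if both sides are vacuum and $\xi=0$. In that case the restriction of $\gamma$ to $TH$ is a trace-free tensor $\am$ on $TH/\R n$, which we call the \emph{amplitude}. The singular part of the Riemann tensor vanishes exactly where $\am$ does. In defining $\am$ we take $n$ affinely parametrized, and equal to $1$ on the future unit normal of the initial slice.

Let $K_0$ be the closure of $\R^3\setminus\bigcup_{i\ge1} K_i$.

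\begin{definition}\label{adm}
Data $(\bar g,\bar k)$ on $\Sigma=\R^3$ are \emph{admissible} if the following hold.

a) The metric $\bar g$ is continuous. On each of $K_0,\dots,K_N$, the pair $(\bar g,\bar k)$ is smooth up to the boundary and solves the vacuum constraints.

b) For $r\ge R$, we have $\bar k=0$ and $\bar g=(1-2M/r)^{-1}dr^2+r^2\sigma$, where $M\ge0$ and $\sigma$ is the round metric.

c) Near each $\partial K_i$, $i\ge1$, the data are induced on $\{t=0\}$ by a Lipschitz vacuum metric defined near $\{0\}\times\partial K_i$ in $\R\times\R^3$. This metric is smooth up to the boundary on both sides of a smooth null hypersurface through $\partial K_i$, and $K_i$ lies on its future side.
\end{definition}

Condition c) is local. It says that the singularity on $\partial K_i$ is an outgoing impulsive wave. The size of the data is measured by
\[
\|(\bar g,\bar k)\|_l=\sum_{i=0}^N\|(\bar g-\delta,\bar k)\|_{C^l(K_i\cap\{r\le R+1\})}.
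\]

The closures of the components into which the fronts cut a spacetime are called \emph{cells}. A \emph{geodesic} is a $C^1$ curve made, locally, of finitely many geodesic segments of the smooth metrics of the cells.

\section{The main theorems}\label{s:thm}

\begin{theorem}\label{thm:main}
Let $K_1,\dots,K_N$ and $R$ be as in Section \ref{s:coord}, satisfying \eqref{triple}, and let $l\in\mathbb N$ and $\delta>0$. There exist $l'$ and $\epsilon>0$ such that all admissible data with $\|(\bar g,\bar k)\|_{l'}\le\epsilon$ have a future development $(\mathcal M,\tg)$ with the following properties.

i) The metric $\tg$ is locally Lipschitz and solves \eqref{eve} in the sense of distributions. The slice $\Sigma$ is a Cauchy hypersurface. Every future directed causal vector is the initial velocity of a unique geodesic, and this geodesic is future complete.

ii) From each $\partial K_i$ there emanates a $C^1$, piecewise smooth null hypersurface $H_i$. The metric is smooth up to the boundary in every cell. Every two fronts meet transversally in a spacelike surface of infinite area, and no three meet.

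iii) The singular part of the curvature on $H_i$ is given by \eqref{delta}. If $d\mu$ is the area element of the cross sections of $H_i$, then $|\am|^2d\mu$ is constant along each generator, also through the collisions. In particular the delta singularity persists on every generator on which it is initially present.

iv) To the future of a hyperboloidal slice, $\tg=\Omega^{-2}g$ on a subset of $\K$. The fields $U=(g,\Omega,s,L,d)$ extend smoothly to the closure in $\K$ of each cell, where they are $\delta$-close to $\Uo$ in $C^l$. The future boundary lies in $\{\Omega=0\}$. It consists of a piecewise smooth null hypersurface $\scri$, on which $d\Omega\neq0$, and of one nondegenerate critical point of $\Omega$. The function $\Omega^{-2}|\am|^2$ is piecewise smooth up to $\scri$.
\end{theorem}

\begin{theorem}\label{thm:data}
Let $K_i$ be closed balls with centers $c_i$ and radii $r_i$, such that the closed balls with centers $c_i$ and radii $128r_i$ are pairwise disjoint. Let $\am_i$ be any smooth symmetric trace-free tensors on $\partial K_i$. There is an $R$ such that, for every $l$ and all small $\varepsilon>0$, there are admissible data which are flat on each $K_i$, $i\ge1$, and have amplitude $\varepsilon\am_i$ on $\partial K_i$. Their norm $\|\cdot\|_l$ tends to $0$ with $\varepsilon$.
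\end{theorem}

We now outline the proof of Theorem \ref{thm:main}. The system \eqref{reg} turns a global problem into one on a compact region. However, it cannot be used across a front: there $d$ is a measure, and it is multiplied by discontinuous coefficients. The system \eqref{sing} can be used across a front, since its unknowns are continuous, but it degenerates at $\scri$.

We therefore work one cell at a time. We use \eqref{sing} to find out how $L$ and $d$ jump across a front. The main point, Proposition \ref{p:rel}, is that all negative powers of $\Omega$ cancel in the answer. The jump relations then provide smooth characteristic data for \eqref{reg} in the next cell, up to and beyond $\scri$. Finally we use \eqref{sing} again, to show that the solution in that cell is physical.

\begin{remark}
Condition \eqref{triple} is empty for $N\le2$. For any $N$, it holds for the balls with $c_i=(0,0,i)$ and $r_i=\kappa\rho(i)$, where $\rho$ is positive and strictly concave on $[1,N]$ and $\kappa$ is small. Indeed, $\zeta\mapsto|x-(0,0,\zeta)|-\kappa\rho(\zeta)$ is strictly convex and $\zeta\mapsto\zeta\omega_3+\kappa\rho(\zeta)$ is strictly concave, so each takes any value at most twice. Thus the two theorems give future complete spacetimes with $N$ waves in which all $N(N-1)/2$ collisions take place.
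\end{remark}

\begin{remark}
The waves are taken outgoing and convex in order to exclude caustics, at which a nonzero amplitude would blow up by the conservation law in iii). We do not treat triple collisions, and we do not discuss uniqueness of the development among rough solutions. The number $l'$ is not made explicit.
\end{remark}

\section{Basic propositions}\label{s:basic}

A smooth function is \emph{flat} on a set if it vanishes there with all its derivatives. A \emph{formal solution} along a hypersurface is a smooth function whose residual is flat there; it is considered modulo flat functions. A formal solution of \eqref{sing} is physical if $z$ and $\Lambda$ are flat. Its prolongation is then a formal solution of \eqref{reg}.

Convergence always means convergence in $C^\infty$. Fields on varying regions converge if they do so after pull-back by diffeomorphisms that converge to the identity.

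The first two propositions adapt Rendall's method \cite{Re}. They concern a system
\begin{equation}\label{gen}
P(U):=g^{\mu\nu}(X,U)\partial_\mu\partial_\nu U-\mathcal F(X,U,\partial U)=0 .
\end{equation}

\begin{proposition}\label{p:formal}
Let $H$ and $H'$ be hypersurfaces meeting transversally in a \emph{corner} $S$. Prescribe smooth values of $U$ on $H$ and on $H'$, equal on $S$. Assume that $H$ is null for these values, and that each of its generators starts on $S$, transversally to $H'$.

a) Exactly one Taylor series along $S$ solves \eqref{gen} and takes the prescribed values. Each of its coefficients is a smooth function of finitely many derivatives of the data.

b) There is a unique formal solution along $H$ with this Taylor series and with the prescribed values on $H$. It exists on a relatively open set $H^\flat\supset S$, which meets each generator in an initial segment. If that segment ends at a point of $H$, then the first transversal derivative of $U$ is unbounded on it. For a linear system, $H^\flat=H$.
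\end{proposition}

\begin{proof}
Take coordinates $(u,v,\theta)$ with $H=\{u=0\}$ and $H'=\{v=0\}$. On $H$ we have $g^{uu}=0$. The vector $n=g^{u\mu}\partial_\mu$ is tangent to the generators, and $n(v)\ne0$ on $S$. Apply $\partial_u^k$ to \eqref{gen} and restrict to $H$. This gives
\[
2n(\partial_u^{k+1}U)=\mathcal F_k ,
\]
where $\mathcal F_k$ depends on $\partial_u^{k+1}U$, on the $\partial_u^jU$ with $j\le k$, and on the tangential derivatives of the latter. The dependence on $\partial_u^{k+1}U$ is affine if $k\ge1$ or if the system is linear. The data on $H'$ give the value of $\partial_u^{k+1}U$ on $S$. Solving these ordinary differential equations in order gives b), with $H^\flat$ the set on which the first one can be solved. Differentiating them along $H$ at $S$ gives a).
\end{proof}

If $H'$ is null as well, then by a) the formal solutions along $H$ and $H'$ have the same Taylor series at $S$. If $H'$ is spacelike, we call Cauchy data on $H'$ \emph{compatible} with the values on $H$ if the formal solution of the Cauchy problem takes those values to infinite order at $S$. Again the two Taylor series then agree.

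\begin{proposition}\label{p:goursat}
Let $\Uo$ be a smooth solution of \eqref{gen} near a compact region $\K$ bounded by a spacelike bottom and a spacelike top. Let $\mathring J\subset\K$ be the intersection of the futures of finitely many null hypersurfaces. Assume that these are pairwise transversal, have no triple points, and do not meet each other on the bottom. The past boundary of $\mathring J$ thus consists of null \emph{faces} and possibly a part of the bottom, joined along disjoint corners.

Consider a sequence of systems, of regions $J$, and of data on the past boundary of $J$, which converge to those of $\Uo$ and $\mathring J$. The data are values on the faces and Cauchy data on the bottom. Assume that the faces are null for these values, that the values agree at corners between faces, and that the data are compatible at corners on the bottom.

Then, from some index on, there is a smooth solution in $J$ with these data, and it converges to $\Uo$.
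\end{proposition}

\begin{proof}
After diffeomorphisms converging to the identity, we may assume $J=\mathring J$. By continuous dependence for ordinary differential equations, the formal solutions of Proposition \ref{p:formal} eventually exist along the whole faces, and they converge to the jets of $\Uo$. On the bottom we take the formal solution of the Cauchy problem.

These jets agree at the corners. By the extension theorems of Borel and Whitney, they are the jets of a smooth function $U^a$ on $\K$. The map from smooth functions to such jets is a continuous surjection of Fr\'echet spaces, so it is open. We can therefore choose $U^a\to\Uo$.

The residual $P(U^a)$ is flat on the faces and tends to $0$. Hence $F=P(U^a)\mathbf 1_{\K\setminus J}$ is smooth and tends to $0$. By Cauchy stability, the equation $P(U)=F$, with the Cauchy data of $U^a$ on the bottom, eventually has a smooth solution on $\K$, and $U\to\Uo$.

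In $\K\setminus J$, the difference $U-U^a$ solves a linear homogeneous wave system with metric $g(X,U^a)$ and zero Cauchy data. The faces are null for this metric, and they are future boundaries of $\K\setminus J$. The energy inequality gives $U=U^a$ there. So $U$ takes the prescribed values on the faces, and $P(U)=0$ in $J$.
\end{proof}

We also use the following uniqueness principle. If a smooth solution of a linear homogeneous wave system on such a region is flat on the past boundary, then it vanishes. To see this, extend it by zero and use uniqueness for the Cauchy problem. The same holds locally, near a point of the past boundary.

We turn to the jumps. Below, $w$ denotes a 1-form that may change from line to line, and $O(\xi)$ denotes terms that are linear in $\xi$ with smooth coefficients.

\begin{proposition}\label{p:ric}
Let $g^\pm$ be smooth metrics which agree on the null hypersurface $H=\{u=0\}$. Write $q=g^+-g^-=u\gamma$, and define $\xi$ on $H$ by \eqref{delta}. Let $\Xi$ be any 1-form equal to $\xi$ on $H$. Then on $H$, with $\nabla=\nabla^-$,
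\begin{equation}\label{ricjump}
[\Ric]_{\alpha\beta}-\nabla^+_{(\alpha}\Xi_{\beta)}=-\nabla_n\gamma_{\alpha\beta}-\tfrac12(\Box u)\gamma_{\alpha\beta}+O(\xi)+(n\odot w)_{\alpha\beta}.
\end{equation}
The trace reversal of the right side, contracted with $n$, is $-\nabla_n\xi+O(\xi)$.
\end{proposition}

\begin{proof}
With $C=\Gamma^+-\Gamma^-$, we have
\[
[\Ric]_{\alpha\beta}=\nabla_\mu C^\mu_{\alpha\beta}-\nabla_\alpha C^\mu_{\mu\beta}+C^\mu_{\mu\lambda}C^\lambda_{\alpha\beta}-C^\mu_{\alpha\lambda}C^\lambda_{\mu\beta}.
\]
On $H$, two covariant derivatives of $q$ commute, because $q=0$ there. Write $\gamma n=\gamma(n,\cdot)$. By \eqref{C},
\begin{align*}
\nabla_\mu C^\mu_{\alpha\beta}&=\nabla_{(\alpha}(\operatorname{div}q)_{\beta)}-\tfrac12\Box q_{\alpha\beta}-(\gamma n)_\lambda C^\lambda_{\alpha\beta},
&\nabla_\alpha C^\mu_{\mu\beta}&=\tfrac12\nabla_\alpha\nabla_\beta\tr q-\tfrac12|\gamma|^2n_\alpha n_\beta,\\
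C^\mu_{\alpha\lambda}C^\lambda_{\mu\beta}&=\tfrac12(\gamma n)_\alpha(\gamma n)_\beta+\tfrac14|\gamma|^2n_\alpha n_\beta,
&C^\mu_{\mu\lambda}C^\lambda_{\alpha\beta}&=\tfrac12(\tr\gamma)\,n_\lambda C^\lambda_{\alpha\beta}.
\end{align*}
Put $\Xi'=\operatorname{div}q-\frac12d\tr q$, which equals $\xi$ on $H$. Adding up,
\[
[\Ric]_{\alpha\beta}=-\tfrac12\Box q_{\alpha\beta}+\nabla_{(\alpha}\Xi'_{\beta)}-\xi_\lambda C^\lambda_{\alpha\beta}-\tfrac12\xi_\alpha\xi_\beta+(n\odot w)_{\alpha\beta}.
\]
Now $\Box q=2\nabla_n\gamma+(\Box u)\gamma$ on $H$, and the symmetrized derivative of $\Xi'-\Xi$ has the form $n\odot w$. This proves \eqref{ricjump}. For the last claim, note that $\nabla_nn$ is parallel to $n$, and that the trace reversal of $n\odot w$ annihilates $n$.
\end{proof}

On a null hypersurface in $\K$, we normalize $n$ by $n(X^0)=-1$. We call the planes tangent to its sections $\{X^0=\text{const}\}$ the \emph{screen}, and let $e_1,e_2$ be a local orthonormal frame of the screen. Let $\nb$ be the null vector orthogonal to the screen with $g(n,\nb)=1$. By the usual null decomposition, a Weyl type tensor $d$ is determined by the endomorphisms $d(Y,Y')$ with $Y,Y'\in TH$, together with the symmetric trace-free tensor $\underline\alpha_{bc}=d(\nb,e_b,\nb,e_c)$.

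\begin{proposition}\label{p:rel}
Let $V^\pm$ be formal solutions of \eqref{sing} along a null hypersurface $H$, with $V^+=V^-$ on $H$ and with $V^-$ physical.

a) If $z^+$ and $\Lambda^+$ vanish at one point of a generator, they vanish along that generator.

b) Suppose $V^+$ is physical too. Let $A$ be the screen part of $\Omega^{-1}\gamma$, where $[\partial g]=n\otimes\gamma$. Then $A$ is trace-free. Put $B_Y=\frac12(AY)\wedge n$. For $Y,Y'$ tangent to $H$ and any $Z$,
\begin{align}
&(\nabla^-_nA)(e_b,e_c)+\tfrac12(\Box u)A(e_b,e_c)=0,\label{j0}\\
&\nabla^+_Y=\nabla^-_Y+\Omega B_Y,\label{j1}\\
&[L](Y,Z)=d\Omega(B_YZ),\label{j2}\\
&[d](Y,Y')=\nabla^-_Y(B_{Y'})-\nabla^-_{Y'}(B_Y)-B_{[Y,Y']}.\label{j3}
\end{align}
The remaining components $\underline\alpha^+$ and $L^+(\nb,\nb)$ satisfy the linear transport equations
\begin{align}
&\Big((\nabla^+_nd^+)(\nb,e_b,\nb,e_c)+\textstyle\sum_a(\nabla^+_{e_a}d^+)(e_a,e_b,\nb,e_c)\Big)^{\circ}=0,\label{j4}\\
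&2(\nabla^+_nL^+)(\nb,\nb)+\textstyle\sum_a(\nabla^+_{e_a}L^+)(e_a,\nb)+d^+(\nabla\Omega,\nb,\nb,n)=0,\label{j5}
\end{align}
where $\circ$ denotes the symmetric trace-free part in $b,c$.
\end{proposition}

\begin{proof}
a) On $H$ we have $[d\Omega]=\omega n$ for a function $\omega$, and $z^+=-\omega n$. Since $[s]=0$, the second equation of \eqref{sing} gives
\[
2n(\omega)+(g^{\mu\nu}\partial_\mu\partial_\nu u)\,\omega=0 .
\]
This proves the claim for $z^+$.

Next, $\Lambda^+=\xi$ on $H$. Since $\pi$ is continuous, $[\partial_\alpha\pi_\beta]=n_\alpha w_\beta$. So \eqref{sL} and \eqref{C} give $2[L]=-\Omega^{-1}n(\Omega)\gamma+n\odot w$. Insert this and the first equation of \eqref{sing} into \eqref{ricjump}, with $\Xi=\Lambda^+$. The result is
\begin{equation}\label{amp}
\nabla^-_n(\Omega^{-1}\gamma)+\tfrac12(\Box u)\,\Omega^{-1}\gamma=O(\xi)+n\odot w .
\end{equation}
Reversing the trace and contracting with $n$ gives $\nabla^-_n\xi=O(\xi)$, which proves the claim for $\Lambda^+$.

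b) The condition $\xi=0$ says that $\gamma(n,Y)=0$ for $Y\in TH$ and that the screen trace of $\gamma$ is zero. Thus $\gamma=\Omega A+n\odot w$ with $A$ trace-free, and \eqref{j0} is the screen part of \eqref{amp}. By \eqref{C}, $C(Y,\cdot)=\frac12(\gamma Y)\wedge n=\Omega B_Y$, which is \eqref{j1}. The identity $\Omega L(Y,Z)=sg(Y,Z)-(\nabla_Y\pi)(Z)$ then gives \eqref{j2}. Equivalently, $[L]Y=-B_Y\nabla\Omega$.

For $Y,Y'$ tangent to $H$, the curvature $R^+(Y,Y')$ is determined by the connection \eqref{j1} along $H$. The $B_Y$ commute with each other, since $n$ is null and orthogonal to the screen. Let $DB$ denote the right side of \eqref{j3}. Then \eqref{fr3} gives
\[
\Omega[d](Y,Y')=\Omega\,DB(Y,Y')+E(Y,Y'),
\]
where
\[
E(Y,Y')=Y(\Omega)B_{Y'}-Y'(\Omega)B_Y+(B_Y\nabla\Omega)\wedge Y'+Y\wedge(B_{Y'}\nabla\Omega).
\]
We have $B_n=0$ and $2B_Y\nabla\Omega=n(\Omega)AY-A(Y,\nabla\Omega)n$. Therefore
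\begin{align*}
2E(n,e_b)&=n(\Omega)\big(Ae_b\wedge n+n\wedge Ae_b\big)=0,\\
2E(e_1,e_2)&=(\tr A)\Big(n(\Omega)\,e_1\wedge e_2+\big(e_1(\Omega)e_2-e_2(\Omega)e_1\big)\wedge n\Big)=0 .
\end{align*}
So $E=0$, and \eqref{j3} follows.

Finally we use $g^{-1}=n\odot\nb+\sum_ae_a\otimes e_a$. The only transversal derivative in $(\operatorname{div}d)(e_b,\nb,e_c)=0$ is $(\nabla_{\nb}d)(n,e_b,\nb,e_c)$. Its symmetric trace-free part vanishes, as it does for any Weyl type tensor. This gives \eqref{j4}. The only transversal derivative in $(\operatorname{div}L)(\nb)=0$ is $(\nabla_{\nb}L)(n,\nb)$. Eliminating it by the first equation of \eqref{fr2} gives \eqref{j5}. In both equations, the screen derivatives fall only on components given by \eqref{j2} and \eqref{j3}. So they are linear ordinary differential equations along the generators, for $\underline\alpha^+$ and $L^+(\nb,\nb)$ respectively.
\end{proof}

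No negative power of $\Omega$ appears in \eqref{j0}--\eqref{j5}.

\section{Initial data in the conformal gauge}\label{s:gauge}

If Theorem \ref{thm:main} were false, there would be a sequence of admissible data, tending to $0$ in every norm $\|\cdot\|_l$, for which its conclusion fails. So we fix a sequence that tends to $0$ in every norm. We will prove the conclusion for all sufficiently late terms, and we suppress the index.

In the Schwarzschild spacetime of mass $M$, with static time $t_S$, put
\[
t=t_S-2M\chi(r)\log(r-2M),
\]
where $\chi\ge0$ is a cutoff equal to $0$ for $r\le R+1$ and to $1$ for $r\ge R+2$. For $r\ge R+2$ the metric is $\eta+\frac{2M}r(dt-dr)^2$. In the coordinates $X$, this gives
\begin{equation}\label{schw}
\Omo^2\tg=\eta+2M\,\Omo^3\,|\vec X|^{-1}\Big(d\,\frac1{|\vec X|-X^0}\Big)^2 .
\end{equation}
This metric is smooth across $\scri$ near $\Sigma'$, and its Weyl tensor is $\Omo$ times a smooth tensor.

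The hypersurface $\Sigma'=\{t=f(r)\}$ coincides with $\Sigma$ for $r\le R+1$, and it is spacelike for small $M$. We fill the wedge between $\Sigma$ and $\Sigma'$ with the Schwarzschild metric. It remains to solve the equations to the future of $\Sigma'$.

\begin{proposition}\label{p:gauge}
There are Cauchy data for \eqref{reg} on $\Sigma'$, smooth on each $K_i$, $i\geq1$, and on the closure of the rest of $\Sigma'$, which converge to the data of $\Uo$ and have the following properties.

a) We have $\Omega=\Omo$ on $\Sigma'$. Where $\Omo>0$, the formal solution with these data is physical and induces the given geometric data.

b) Let $V^+$ and $V^-$ be the Taylor series of $(g,\Omega,d\Omega)$ at $\partial K_i$, from the inside and from the outside. They agree on the outgoing null hypersurface through $\partial K_i$, to infinite order at $\partial K_i$.
\end{proposition}

\begin{proof}
On each smooth piece, the geometric data have a formal vacuum development, computed for instance in Gaussian normal coordinates. To solve \eqref{gauge} formally, we need Dirichlet and Neumann values on $\Sigma'$ for each $\phi\in\{\Omega,X^0,\dots,X^3\}$. Take the Minkowskian Dirichlet values everywhere.

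\emph{Outside the bodies.} For $r\le R+1$ take the Minkowskian Neumann values. For $r\ge R+2$ take the Neumann values of the functions $\Omo$ and $X$ used in \eqref{schw}. Interpolate in between.

Near $\scri$, write $\Omega=\theta\Omo$. Then \eqref{gauge} consists of the conformal wave equation for $\theta$ with respect to the metric \eqref{schw}, followed by the wave equation for the coordinates. Both are regular across $\scri$. So the Taylor series of $g$, $\Omega$, $s=\frac14\Box\Omega$, $L=\frac12\Ric$ and $d$ are smooth on $\Sigma'$, also across $\scri$. They converge to those of $\Uo$.

\emph{Inside $K_i$.} We work in the spacetime of Definition \ref{adm}~c), with front $H$. Let $\phi^-$ solve \eqref{gauge} on the past side near $\partial K_i$, with the data just chosen. Let $\phi^+$ be the formal solution along $H$ on the future side which equals $\phi^-$ on $H$ and has the chosen Dirichlet values on $K_i$. It is given by Proposition \ref{p:formal}.

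We claim that $[d\phi]=0$. Write $[d\phi]=\omega n$. Subtracting the two wave equations gives
\[
2n(\omega)+(\Box u)\omega=\xi(\nabla\phi^+).
\]
For $\phi=\Omega$ the metric is $\tg$, which has $\xi=0$. Also $\omega=0$ on $\partial K_i$, because the Dirichlet values are smooth across $\partial K_i$. Hence $[d\Omega]=0$ on $H$. It follows that $\Omega^2\tg$ has $\xi=0$ too, and the same argument gives $[dX^\alpha]=0$.

So in the coordinates $X$, the fields $g$, $\Omega$ and $d\Omega$ of the two sides agree on $H$. Therefore b) holds as soon as the Neumann values on $K_i$ have the same Taylor series at $\partial K_i$ as the normal derivative of $\phi^+$.

These Taylor series converge to the Minkowskian ones. Indeed, in Gaussian coordinates on either side, the Taylor coefficients of $\tg^\pm$ at $\partial K_i$ are universal smooth functions of finitely many derivatives of $(\bar g,\bar k)$. So are those of $H$ with its affine parameter. The two copies of $H$ are identified by means of this parameter, since $C(n,n)=0$. By Proposition \ref{p:formal}~a), the Taylor coefficients of $\phi^+$ are such functions as well, and for flat data they have the Minkowskian values.

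By Borel's theorem and the open mapping theorem, we can now choose Neumann values on $K_i$ which have these Taylor series and converge to the Minkowskian values.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:p1}

\textbf{The induction.}
For $I\subset\{1,\dots,N\}$, let $\mathring J_I$ be the part of $\K$ that lies to the future of all $\Ho_i$ with $i\in I$. By induction on $|I|$, we construct
\begin{itemize}
\item a region $J_I$ converging to $\mathring J_I$;
\item a smooth solution $U^I$ of \eqref{reg} on $J_I$, converging to $\Uo$;
\item null hypersurfaces $H^I_j\subset J_I$ for $j\notin I$, converging to $\Ho_j\cap\mathring J_I$ (some may be empty).
\end{itemize}
We write $I\setminus i$ for $I\setminus\{i\}$, and $I\setminus ik$ for $I\setminus\{i,k\}$.

Let $J_\emptyset=\K$. Extend the data of Proposition \ref{p:gauge} from the exterior into the bodies, smoothly and preserving convergence. Let $U^\emptyset$ be the solution given by Cauchy stability, and let $H_j^\emptyset$ be its outgoing null hypersurface through $\partial K_j$.

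For $I\ne\emptyset$, the faces of $J_I$ are $F_i=H_i^{I\setminus i}$, $i\in I$. If $I=\{i\}$, the past boundary also contains $K_i$. The solution $U^I$ will have the same $g$, $\Omega$ and $s$ on $F_i$ as $U^{I\setminus i}$.

Once $U^I$ is known, we define $H_j^I$ as follows. Take the generators of $H_j^{I\setminus i}$ at the points where they meet $F_i$, for $i\in I$, and continue them as null geodesics of $g^I$. They start orthogonally to spacelike surfaces, so they rule a null hypersurface. It converges to $\Ho_j\cap\mathring J_I$.

With this definition, two faces $F_i$ and $F_k$ of $J_I$ start from the same corner
\[
S=H_i^{I\setminus ik}\cap H_k^{I\setminus ik}.
\]
By \eqref{triple}, different corners are disjoint.

Let $u_j$ be smooth functions on $J_I$ with zero set $H_j^I$, converging to defining functions of the $\Ho_j$ that are positive to the future. Set
\[
C_I=\{X\in J_I:\ u_j\le0\text{ for all }j\notin I\},\qquad
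M_I=\{X\in C_I:\ \Omega^I>0,\ \partial_0\Omega^I<0\}.
\]
Since $\partial_0\Omo=2X^0$, the condition $\partial_0\Omega^I<0$ is automatic outside $O$. At each point of the top, either $\Omo<0$ or $\partial_0\Omo>0$. So $M_I$ stays away from the top. The inductive statement includes the following claim.

\medskip
\emph{$(*)$ The solution $U^I$ is physical on $M_I$. On $F_i\cap M_I$, the fields $(g,\Omega,d\Omega)$ of $U^I$ and $U^{I\setminus i}$ agree, and the relations of Proposition \ref{p:rel}~b) hold. The tensor $A$ in them is the restriction of a smooth tensor on $F_i$ that converges to $0$.}
\medskip

Since $s\to-2$, claim $(*)$ and \eqref{fr1} show that $\nabla\Omega$ is timelike on $M_I$. So $\Omega$ decreases along future directed causal curves there.

Assume that everything has been proved for the proper subsets of $I$. If $I=\emptyset$, only Step 4 below is needed. Otherwise, let $F_i^\circ$ be the part of $F_i\cap M_{I\setminus i}$ that lies on none of the fronts with index outside $I$. By the monotonicity of $\Omega$, the set $F_i^\circ$ contains with each point the whole preceding part of its generator. On $F_i$ we write $U^-=U^{I\setminus i}$.

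\medskip\noindent
\textbf{Step 1. A formal physical solution along the faces.}
On each $F_i^\circ$, prescribe for \eqref{sing} the values $V^-$ of $(g,\Omega,d\Omega)$ taken from $U^-$. At a corner between $F_i^\circ$ and $F_k^\circ$ the two sets of values agree, because by $(*)$ both equal those of $U^{I\setminus ik}$. If $I=\{i\}$, we use the data on $K_i$ as well; they are compatible by Proposition \ref{p:gauge}~b). Proposition \ref{p:formal} gives a formal solution $V^+$ along sets $F_i^\flat\subset F_i^\circ$.

We claim that $V^+$ is physical. At $\partial K_i$, the forms $z^+$ and $\Lambda^+$ are flat by Proposition \ref{p:gauge}~a). Consider a corner $S$ between two faces. The form $z^+$ annihilates $TF_i$ and $TF_k$, so $z^+=0$ on $S$. Moreover,
\begin{equation}\label{corner}
\partial g^+=\partial g^{I\setminus i}+\partial g^{I\setminus k}-\partial g^{I\setminus ik}\qquad\text{on }S.
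\end{equation}
Indeed, for $Y\in TF_i$ we have $Yg^+=Yg^{I\setminus i}$ and $Yg^{I\setminus k}=Yg^{I\setminus ik}$. The same holds with $i$ and $k$ exchanged, and $TF_i+TF_k$ is the whole tangent space. Since $\Lambda$ is linear in $\partial g$, we get $\Lambda^+=0$ on $S$.

By Proposition \ref{p:rel}~a), $z^+=\Lambda^+=0$ on the sets $F_i^\flat$. Now $z^+$ is a formal solution of the linear homogeneous system \eqref{subz} with zero values on the faces. So it is flat, by Proposition \ref{p:formal}. The same argument then applies to $\Lambda^+$, by \eqref{subL}. This proves the claim.

Thus the prolongation of $V^+$ satisfies \eqref{j0}--\eqref{j5} on $F_i^\flat$. By \eqref{corner}, its tensor $A$ agrees on $S$ with the tensor $A$ of the same front before the collision, that is, of the $i$-th face of $J_{I\setminus k}$.

\medskip\noindent
\textbf{Step 2. Smooth data on the whole faces.}
We now use \eqref{j0}--\eqref{j5} as \emph{definitions} on all of $F_i$, including the part where $\Omega\le0$. For $g$, $\Omega$, $s$ and $d\Omega$ we take the values of $U^-$.

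First solve \eqref{j0} for $A$. The initial value on $\partial K_i$ is taken from $V^+$. The initial value on a corner $S$ is the tensor $A$ before the collision, which is smooth on all of $S$ by $(*)$.

Next, \eqref{j2} and \eqref{j3} give all of $L^+$ and $d^+$ except $L^+(\nb,\nb)$ and $\underline\alpha^+$. The algebraic conditions \eqref{j3} are overdetermined. Here and below, we solve an injective linear system by applying a fixed smooth left inverse. This gives a smooth answer everywhere, and it gives the true solution wherever one exists.

We need initial values for the two remaining components. On $\partial K_i$ we take them from the Cauchy data. On a corner $S$, the relations \eqref{j2} and \eqref{j3} of the \emph{two} faces together determine $L^+$ and $d^+$. To see this, use $TS$ as the screen for $F_i$, so that $\nb$ is tangent to the generators of $F_k$. Then $L(\nb,\nb)$ and $\underline\alpha$ are among the components prescribed by the relations on $F_k$. A left inverse therefore gives smooth corner values $(L,d)_S$ on all of $S$.

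With these initial values, solve \eqref{j4} and then \eqref{j5}. Finally, consider the difference on $S$ between the resulting $(L^+,d^+)$ on $F_i$ and $(L,d)_S$. Extend it to $F_i$ so that its components are constant along the generators, and subtract it from $(L^+,d^+)$.

The data so obtained are smooth on each face and agree at the corners. The faces are null for them. They converge to the values of $\Uo$, because only linear ordinary differential equations with convergent coefficients and initial values were solved.

By Step 1, at the corner points of $F_i^\flat$ all the algebraic systems above are solved by the prolongation of $V^+$. So nothing is subtracted on the generators that start there. By uniqueness for ordinary differential equations, \emph{the data equal the prolongation of $V^+$ on $F_i^\flat$}. In particular, if $I=\{i\}$, they are compatible with the Cauchy data on $K_i$.

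Proposition \ref{p:goursat} now gives the solution $U^I$ on $J_I$, and $U^I\to\Uo$.

\medskip\noindent
\textbf{Step 3. $\Z(U^I)$ is flat on the faces.}
Along the sets $F_i^\flat$, both $U^I$ and the prolongation of $V^+$ are formal solutions of \eqref{reg}, with the same data. By Proposition \ref{p:formal} they coincide. Since $U^I$ is smooth on all of $F_i$, the first transversal derivative of $V^+$ is bounded on $F_i^\flat$. Hence $F_i^\flat=F_i^\circ$.

So $\Z(U^I)$ is flat on $F_i^\circ$, and the assertions of $(*)$ about the faces hold there. By continuity they hold on $F_i\cap M_I$.

\medskip\noindent
\textbf{Step 4. $U^I$ is physical.}
Write $U=U^I$, and let $M^\circ=M_I\cap\bigcap_{j\notin I}\{u_j<0\}$. By Step 3 and Proposition \ref{p:gauge}~a), $\Z$ is flat at the points of $M^\circ$ that lie on the past boundary of $J_I$. Suppose that $\Z$ does not vanish identically on $M^\circ$.

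The vector $\nabla u_j$ is null and past directed on $H^I_j$. Near $H_j^I$, it therefore differs from such a vector by $O(|u_j|)$. So for small $\kappa>0$, the function
\[
\tau_0=X^0-\kappa\sum_{j\notin I}\log(-u_j)
\]
has past directed timelike gradient wherever all $u_j<0$. Let $\tau=\tau_0-\log\Omega$. Then $\tau$ is bounded below, and $\partial_0\tau>0$ on $M^\circ$.

Let $p$ be a limit point of a sequence that minimizes $\tau$ on $\{\Z\neq0\}\cap M^\circ$. Then $\Omega(p)>0$ and $u_j(p)<0$ for all $j\notin I$. We claim that $\Z$ is flat at $p$. There are two cases.
\begin{itemize}
\item If $p$ is on the past boundary of $J_I$, then $p\notin O$, so $p\in M^\circ$, and the claim is known.
\item Otherwise, the points just below $p$ on the $X^0$-line lie in $M^\circ$, because $\partial_0^2\Omega>0$. They have smaller $\tau$, so $\Z$ vanishes near them. The claim follows by continuity.
\end{itemize}
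Consequently $g(\nabla\Omega,\nabla\Omega)=2\Omega s<0$ at $p$. Hence $p\in M^\circ$, and $\nabla\tau$ is timelike near $p$.

Near $p$, let $G=J_I\cap\{\tau\ge\tau(p)\}$. The argument just given shows that $\Z$ is flat on the whole past boundary of $G$. Extend $U$ smoothly to a full neighborhood of $p$, and let $V=(g,\Omega,d\Omega)$. Let $P$ be the operator of \eqref{sing}. The function $P(V)\mathbf 1_{\R^4\setminus J_I}$ is smooth near $p$. Solve
\[
P(V')=P(V)\mathbf 1_{\R^4\setminus J_I}
\]
near $p$, with the Cauchy data of $V$ on $\{\tau=\tau(p)\}$.

As in Proposition \ref{p:goursat}, $V'=V$ outside $J_I$ for $\tau\ge\tau(p)$. On $J_I\cap\{\tau=\tau(p)\}$, both $V$ and $V'$ are formal solutions with the same Cauchy data. Thus $V'$ solves \eqref{sing} in $G$, and $V'-V$ is flat on the past boundary of $G$. By \eqref{subz}, \eqref{subL} and the uniqueness principle, $V'$ is physical near $p$ in $G$.

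Its prolongation $U'$ therefore solves \eqref{reg}, and $U'-U$ is flat on the past boundary of $G$. By the uniqueness principle again, $U'=U$ near $p$ in $G$. So $\Z$ vanishes near $p$ in $J_I$, which contradicts the choice of $p$.

Hence $\Z=0$ on $M^\circ$, and by continuity on $M_I$. This proves $(*)$ and closes the induction, which has finitely many steps.

\medskip\noindent
\textbf{The spacetime.}
The hypersurface $H_j^I\cap C_I$ is the common boundary of $C_I$ and $C_{I\cup\{j\}}$. Around each corner, four such hypersurfaces bound four cells. As the configuration converges to the Minkowskian one, the $C_I$ tile $\K$.

On $M=\bigcup_IM_I$, define $U$ cell by cell. By $(*)$, the fields $g$, $\Omega$ and $d\Omega$ are continuous on $M$. So $\tg=\Omega^{-2}g$ is locally Lipschitz, it is vacuum in each cell, and it has $\xi=0$ on the faces. The Christoffel symbols are bounded and piecewise smooth, so their derivatives carry no mass on the corners. By \eqref{delta}, $\tg$ solves \eqref{eve}. The pieces $H_j^I\cap M_I$ have the same tangent spaces at the corners, and together they form the front $H_j$.

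We attach the Schwarzschild wedge of Section \ref{s:gauge} along $\Sigma'$. The junction is smooth, by local uniqueness for the smooth Cauchy problem. This defines $(\mathcal M,\tg)$.

The equations \eqref{fr1} hold on the closure of each $M_I$. So at a point of $\overline M$ with $\Omega>0$, the gradient $\nabla\Omega$ is timelike, and the point belongs to $M$. Thus the sets $M\cap\{\Omega\ge\lambda\}$, $\lambda>0$, are compact. A past inextendible causal curve from a point of $M$ stays in one of these sets until it reaches $\Sigma'$. It then crosses the wedge and reaches $\Sigma$. So $\Sigma$ is a Cauchy hypersurface.

It also follows that the future boundary of $M$ lies in $\{\Omega=0\}$. By \eqref{fr1} it is null wherever $d\Omega\ne0$. Since $\Omega\to\Omo$, the function $\Omega$ has exactly one critical point $p_*$. This point lies in $O$ and is nondegenerate.

We claim that $p_*$ is on the boundary of $M$. The points of $O$ at which the spatial gradient of $\Omega$ vanishes form a curve that starts in $M$ and passes through $p_*$. Before $p_*$, the form $d\Omega$ is a negative multiple of $dX^0$ on this curve, so it is timelike. By \eqref{fr1}, the curve cannot leave $M$ before $p_*$. Hence $p_*\in\overline M$, and \eqref{fr1} gives $\Omega(p_*)=0$.

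Any two of the bodies are separated by a plane, so $h_i-h_j$ changes sign. Hence $\Ho_i\cap\Ho_j$ meets $\scri$. It does so transversally, because three distinct null directions are linearly independent. The same is then true of $H_i\cap H_j$. Its physical area, which is the integral of $\Omega^{-2}$ against the area element of $g$, is therefore infinite. This proves ii).

Equation \eqref{j0} is invariant under the rescaling $(n,A)\mapsto(\varphi n,A/\varphi)$. If $n$ is affinely parametrized, then $\Box u$ is the expansion of $n$. So $|A|_g^2\,d\mu_g$ is constant along the generators, and by Step 1 it is continuous at the collisions. A conormal is affinely parametrized for $g$ exactly when it is so for $\tg$. Moreover,
\[
|\am|_{\tg}=\Omega|A|_g,\qquad d\mu_{\tg}=\Omega^{-2}d\mu_g .
\]
This proves iii), and it completes the proof of iv).

\medskip\noindent
\textbf{Geodesic completeness.}
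A causal vector at a point of a front is either transversal to the front or tangent to its generator. In the first case, the geodesic enters the future side. In the second case, it follows the generator, which is a geodesic for both adjacent metrics because $C(n,n)=0$. A causal curve crosses each front at most once. So causal geodesics exist and are unique, and each consists of finitely many smooth segments.

A geodesic that remains in the Schwarzschild wedge is complete. Consider one in $M$. Let $\varpi=\tg(\dot X,\cdot)$, and let $c=-\tg(\dot X,\dot X)$, which is a nonnegative constant. Hamilton's equations are
\[
\dot X^\alpha=\Omega^2g^{\alpha\beta}\varpi_\beta,\qquad
\dot\varpi_\alpha=-\tfrac12\Omega^2\,\partial_\alpha g^{\mu\nu}\,\varpi_\mu\varpi_\nu+c\,\Omega^{-1}\partial_\alpha\Omega .
\]
Both $\partial g$ and $\partial\Omega$ are bounded on $M$. Since the curve is causal, $\Omega^2|\varpi|$, $|\dot X|$ and $\dot X^0$ are comparable. Hence $Q=|\varpi|+\Omega^{-1}$ satisfies
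\[
\dot Q\le C(1+\dot X^0)\,Q .
\]
The coordinate $X^0$ is bounded. By Gr\"onwall's inequality, $Q$ is bounded on every finite interval of the affine parameter. On such an interval the geodesic therefore stays in a compact set $M\cap\{\Omega\ge\lambda\}$ with bounded velocity, and it can be continued. This proves i), and Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:data}}\label{s:p2}

\textbf{One wave.}
By translation and scaling, let $K$ be the unit ball, with prescribed tensor $\am$. Put $u=t-r+1$ and $v=t+r-7$, so that $\eta=-du\,dv+r^2\sigma$. We keep the flat metric to the future of $H=\{u=0\}$. We construct the solution on its past side, in the region
\[
D=\{u\le0,\ v\le0,\ t\ge-\tfrac12\}.
\]
The two faces of $D$ meet in the sphere $S=\{t=3,\ r=4\}$.

Let $\hat\sigma=\sigma\exp(-\frac14\varepsilon u\,\am)$, where $\am$ is viewed as an endomorphism. Consider the auxiliary metric
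\[
\hat g=-du\,dv+r^2\Phi^2e^{v\psi}\,\hat\sigma_{ab}\,(d\theta^a-b^adv)(d\theta^b-b^bdv),
\]
where $\Phi$, $b$ and $\psi$ depend on $(u,\theta)$. Let $\hat G$ be its Einstein tensor.

On $\{v=0\}$, the equations $\hat G(\partial_u,\cdot)=0$ are the usual null constraints; see \cite[Ch.~2]{Ch} or \cite{An}. They are linear ordinary differential equations along the generators, to be solved in the following order.
\begin{itemize}
\item The Raychaudhuri equation $\partial_u^2(r\Phi)=-\frac18|\partial_u\hat\sigma|_{\hat\sigma}^2\,r\Phi$.
\item An equation of first order for the torsion, which is a multiple of $\partial_ub$.
\item An equation of first order for the transversal expansion $r^{-1}+\psi+\operatorname{div}b$. It expresses the $u$-derivative of this quantity through the two expansions, the torsion and the Gauss curvature of the sections.
\end{itemize}
We solve them with $\Phi=1$ and $\partial_u\Phi=b=\partial_ub=\psi=0$ at $u=0$. On $S$ the expansions, the torsion and the Gauss curvature then have their Minkowskian values. So the third equation gives $\partial_u\psi=0$ at $u=0$. Consequently $\hat g\to\eta$ as $\varepsilon\to0$, and
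\begin{equation}\label{hatg}
\eta-\hat g=\tfrac14\varepsilon\,u\,r^2\,\am+O(u^2).
\end{equation}
The pair $(\eta,\hat g)$ thus has $\xi=0$ on $H$. Proposition \ref{p:ric} with $\Xi=0$ gives $\hat G(n,\cdot)=0$ on $H$. So this identity holds on both faces of $D$.

Now let $\Xi^\lambda=\tg^{\mu\nu}(\tilde\Gamma-\hat\Gamma)^\lambda_{\mu\nu}$, and solve the wave system
\[
\Ric(\tg)_{\alpha\beta}=\tilde\nabla_{(\alpha}\Xi_{\beta)}\quad\text{in }D,\qquad \tg=\hat g\quad\text{on both faces}.
\]
By Proposition \ref{p:goursat} with time reversed, there is a solution for small $\varepsilon$, and $\tg\to\eta$.

On $S$ we have $\partial\tg=\partial\hat g$, so $\Xi=0$ there. On each face, $\Xi$ is the form $\xi$ of the pair $(\tg,\hat g)$. Proposition \ref{p:ric} gives
\[
\nabla_n\xi+O(\xi)=\hat G(n,\cdot)=0 .
\]
Hence $\Xi=0$ on both faces. By the Bianchi identity, $\Xi$ solves a linear homogeneous wave system. So it is flat on the faces, and it vanishes in $D$. Thus $\tg$ is a vacuum metric.

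The form $\xi$ is additive, so it vanishes on $H$ for the pair $(\eta,\tg)$. Joining $\tg$ to $\eta$ along $H$ therefore gives a Lipschitz solution of \eqref{eve}. By \eqref{hatg}, its amplitude on $S$ is $\frac14\varepsilon\am$ in an orthonormal frame. By the screen part of \eqref{ricjump}, the amplitude in such a frame is proportional to $1/r$ along the generators. So it equals $\varepsilon\am$ on $\partial K$.

The induced data on $\{t=0,\ r\le7\}$ are flat on $K$ and satisfy Definition \ref{adm}~c). They converge to the flat data on each side of $\partial K$.

\medskip\noindent
\textbf{Gluing.}
We use the following special case of \cite[Theorem 1.7]{MOT}, together with the persistence of regularity stated after that theorem. Let $\mathbf Q=(\mathbf E,\mathbf P,\mathbf C,\mathbf J)$ be the ADM flux integrals, averaged over an annulus. They are linear in $(\bar g-\delta,\bar k)$, and they are conserved for solutions of the linearized constraints.

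\medskip
\emph{For $k>\frac32$ there are $c,C>0$ with the following property. Let smooth solutions of the constraints be given on $\{1<r<2\}$ and on $\{32<r<64\}$. Let $\Delta\mathbf Q$ be the outer charge minus the inner one, and let $\mathcal N$ be the sum of the squared $H^k\times H^{k-1}$ distances of the two solutions from $(\delta,0)$. Assume}
\[
0<\Delta\mathbf E<c,\qquad |\Delta\mathbf P|+|\Delta\mathbf C|+|\Delta\mathbf J|+\mathcal N<c\,\Delta\mathbf E .
\]
\emph{Then both extend to one smooth solution on $\{1<r<64\}$, whose squared distance from $(\delta,0)$ is less than $C\Delta\mathbf E$.}
\medskip

Fix $k=l+3$. Construct the one-wave data around each $K_i$. Let $m^2$ be $\varepsilon$ plus the sum of their distances from $(\delta,0)$ in $H^k\times H^{k-1}$ on the annuli $\{2r_i<|x-c_i|<4r_i\}$. Then $m\to0$ as $\varepsilon\to0$. Consider the Brill--Lindquist data
\[
\bar g=\Big(1+\sum_j\frac{m}{2|x-c_j|}\Big)^4\delta,\qquad \bar k=0 .
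\]
We compute their charges on $\{64r_i<|x-c_i|<128r_i\}$, centered at $c_i$. The terms with $j\ne i$ contribute nothing at linear order, because they solve the linearized constraints in the whole ball. The term with $j=i$ is spherically symmetric. So $\mathbf E$ is a positive multiple of $m$ up to $O(m^2)$, and the other charges are $O(m^2)$. The charges of the one-wave data are $O(m^2)$, and $\mathcal N=O(m^2)$.

After scaling by $2r_i$, the gluing theorem applies for small $\varepsilon$. It inserts each wave into the Brill--Lindquist data, leaving the wave unchanged for $|x-c_i|<4r_i$.

Finally choose $R_0\ge1$ such that all the gluing regions lie in $\{r<R_0/2\}$. On $\{R_0<r<2R_0\}$, the data and their charges are $O(m)$. Apply the gluing theorem once more, at scale $R_0$, with outer data the Schwarzschild data of mass $M=m^{1/2}$. Now $\Delta\mathbf E$ is comparable to $M$, while $\mathcal N$ and the other charge differences are $O(M^2)$. So the hypotheses hold for small $\varepsilon$.

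The resulting data are admissible with $R=64R_0$. By Sobolev embedding, their norm $\|\cdot\|_l$ tends to $0$ with $\varepsilon$. \qed

\end{document}
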